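\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\epsilon}
\newcommand{\NR}{Ne\v{s}et\v{r}il--R\"odl}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\val}{val}

\title{A quantitative \NR{} theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \NR{} theorem says that for all finite ordered structures $A$ and $B$ and every $r$ there is a structure $C$, all of whose irreducible substructures embed in $B$, such that every $r$-coloring of the copies of $A$ in $C$ has a monochromatic copy of $B$. We show that $C$ need only be about one exponential larger than the corresponding hypergraph Ramsey number. This gives a tower of height $|A|+1$, where height $|A|$ is necessary.

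In two cases we remove the extra exponential. We determine the tower height of Folkman numbers for colorings of $t$-cliques, for every $t$ and at least four colors. We also show that, if nothing is forbidden, the size of $C$ is at most a power of the Ramsey number.

The main ingredients are a dense model theorem with polynomial bounds for random colorings of small patterns and an algebraic clique-free graph in which such patterns are evenly distributed.
\end{abstract}

\maketitle

\section{Introduction}

The \NR{} theorem \cite{NR77,NR83} is the central result of structural Ramsey theory. It contains Ramsey's theorem, the induced Ramsey theorem and Folkman's theorem \cite{Fol} as special cases.

To state it, fix a finite relational language $L$. An \emph{ordered structure} is a finite $L$-structure with a linear order on its vertices. A \emph{copy} of $A$ in $C$ is an induced substructure isomorphic to $A$ as an ordered structure. We write $C\to(B)^A_r$ if, for every $r$-coloring of the copies of $A$ in $C$, there is a copy of $B$ in which all copies of $A$ have the same color. A structure is \emph{irreducible} if any two distinct vertices occur together in a tuple of some relation, the order not being counted as a relation. The irreducible graphs are the cliques.

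\begin{theorem}[\NR{} theorem]\label{thm:NR}
For all ordered structures $A$ and $B$ and every $r$, there is an ordered structure $C$ such that $C\to(B)^A_r$ and every irreducible substructure of $C$ embeds in $B$.
\end{theorem}

Without the condition on irreducible substructures, this was also proved by Abramson and Harrington \cite{AH}.

How large must $C$ be? The benchmark is the Ramsey number $R_t(n;r)$, the least $R$ such that every $r$-coloring of the $t$-subsets of an $R$-set has a monochromatic $n$-set. Put $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. Erd\H{o}s and Rado \cite{ER} proved that $R_t(n;r)\le\tw_t(O_{t,r}(n))$, and the stepping-up lemma of Erd\H{o}s and Hajnal gives $R_t(n;4)\ge\tw_t(\Omega_t(n))$ for large $n$ (see \cite[\S4.7]{GRS}). Thus a tower of height $|A|$ cannot be avoided in Theorem~\ref{thm:NR}. The standard proof, by the partite construction \cite{NR89}, gives far larger bounds, since it applies the Hales--Jewett theorem once for each copy of $A$ in an auxiliary Ramsey structure.

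Good bounds are known when the colored objects are edges. R\"odl, Ruci\'nski and Schacht \cite{RRS} and Balogh and Samotij \cite{BS} proved exponential-type bounds for Folkman numbers. Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM} proved that induced Ramsey numbers of graphs are exponential (see also \cite{Nen}). Conlon, Dellamonica, La Fleur, R\"odl and Schacht \cite{CDLRS} bounded induced Ramsey numbers of hypergraphs by a power of the usual Ramsey number.

Much less is known when the colored objects are larger than the edges. A union bound over colorings is then of little use, since a graph on $N$ vertices has fewer than $N^2$ random bits, while a coloring of its triangles can have order $N^3$. It was conjectured in \cite{CDLRS} that a double exponential bound holds for induced copies under colorings of triangles. Basu, R\"odl and Sales \cite{BRS} note that all known proofs give tower-type bounds for this problem. They obtain bounds of fixed height for some special graphs $B$, such as a triple exponential bound when no two triangles of $B$ share an edge. These results place no restriction on the cliques of $C$.

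Our main result is that the whole of Theorem~\ref{thm:NR} costs at most one exponential more than Ramsey's theorem.

\begin{theorem}[Quantitative \NR{} theorem]\label{thm:main}
For every $L$ and $t\ge2$, there is a constant $c$ such that the following holds. If $|A|=t<|B|=n$, $r\ge2$ and $R=R_t(n;r)$, then Theorem~\ref{thm:NR} holds with
\[
\log_2|C|\le R^{n^c}.
\]
In particular, if $t\ge3$, then $|C|\le\tw_{t+1}(O_{L,t,r}(n))$.
\end{theorem}

We do not know whether the extra exponential is ever needed. We can remove it in two basic cases. For the first, let the \emph{Folkman number} $f_t(n;r)$ be the least number of vertices in a $K_{n+1}$-free graph $G$ with $G\to(K_n)^{K_t}_r$. Clearly $f_t(n;r)\ge R_t(n;r)$.

\begin{theorem}[Folkman numbers]\label{thm:folkman}
For all $t,r\ge2$ and $n>t$,
\[
f_t(n;r)\le\tw_t(O_{t,r}(n^7)).
\]
Hence $f_t(n;r)=\tw_t(n^{\Theta(1)})$ for every fixed $t\ge2$ and $r\ge4$.
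\end{theorem}

The second case is the Abramson--Harrington theorem.

\begin{theorem}[Unrestricted Ramsey numbers]\label{thm:poly}
For every $t\ge2$, there is a constant $c$ such that the following holds. Let $|A|=t<|B|=n$, $r\ge2$ and $R=R_t(n;r)$, and put $a=\sum_{E\in L}n^{\operatorname{arity}(E)}$. Then there is an ordered structure $C$ with $C\to(B)^A_r$ and
\[
|C|\le(2^aR^n)^c.
\]
If $B$ is a graph or a uniform hypergraph, then $C$ may be taken to be one too.
\end{theorem}

The conjecture from \cite{CDLRS} follows by taking $A=K_3$.

We prove Theorems~\ref{thm:main} and~\ref{thm:poly} by transference. Given a coloring of a suitable host, we produce a random coloring of a much denser object, which may contain forbidden substructures, in such a way that every permitted configuration sees almost the same distribution of colors as it does in the host. A monochromatic configuration in this dense model then yields one in the host. The model exists as soon as the host carries consistent distributions on the copies of all permitted patterns of polynomial size. We construct such a host at the cost of one exponential. When nothing is forbidden, a random host will do, and a sampling argument shrinks it to polynomial size. For Theorem~\ref{thm:folkman}, we run the argument of Erd\H{o}s and Rado inside our host, so that its exponential and ours are paid at the same time.

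Section~\ref{sec:defs} states the transference theorem and the three tools that we need. In Section~\ref{sec:NR}, we deduce Theorems~\ref{thm:main} and~\ref{thm:poly}, and in Section~\ref{sec:folkman} we deduce Theorem~\ref{thm:folkman}. The tools are proved in Sections~\ref{sec:model}, \ref{sec:host} and~\ref{sec:sampling}. Section~\ref{sec:remarks} contains some open questions.

\section{Definitions and results}\label{sec:defs}

\subsection*{Notation}
Logarithms and entropies are to base $2$, and $[N]=\{1,\dots,N\}$. We write $|P|$ for the number of vertices of $P$ and $P'\subseteq P$ if $P'$ is an induced substructure of $P$. Embeddings are always induced. Two probability distributions are \emph{$\eta$-close} if their total variation distance is at most $\eta$.

\subsection{A transference theorem}

\begin{definition}[Patterns]
Let $J$ be a finite set. A \emph{$J$-partite structure}, or \emph{pattern}, is an unordered structure $P$ with a projection $\pi$ from its vertices to $J$ such that the vertex set of each tuple in each relation is \emph{transversal}, meaning that $\pi$ is injective on it. Embeddings and homomorphisms of patterns must commute with $\pi$.
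\end{definition}

In a $J$-partite graph, every clique is transversal. The following theorem takes the place of the partite construction.

\begin{theorem}[Transference theorem]\label{thm:transfer}
For every $t$, there is a constant $c$ such that the following holds for all $N,n,r\ge2$. Consider a simplicial complex on an $N$-set $J$ in which every singleton is a face and every face has at most $n$ elements. Then there is a $J$-partite graph $\Gamma$ with $\log|\Gamma|\le(N^n\log r)^{cn^2}$ such that:
\begin{enumerate}
\item[(i)] every clique of $\Gamma$ projects to a face;
\item[(ii)] for every $r$-coloring $\chi$ of the $t$-cliques of $\Gamma$, there is an $r$-coloring $u$ of the $t$-element faces such that every face is the projection of a clique all of whose $t$-subsets $T$ satisfy $\chi(T)=u(\pi(T))$.
\end{enumerate}
\end{theorem}

\subsection{Dense model theorem}

A \emph{cell} is a pattern whose vertex set is a subset of $J$, with $\pi$ the identity. Different cells may have the same vertex set. We enlarge patterns by the following operation.

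\begin{definition}[Join]
Let $\tau\subseteq Q$ be cells and let $P$ be a pattern. The pattern $(Q,\tau)*P$ is obtained from $P$ by adding one new vertex over each vertex of $Q\setminus\tau$. Tuples inside $P$ are unchanged. A tuple containing a new vertex lies in a relation if and only if its vertex set is transversal, its old vertices project into $\tau$, and its projection lies in that relation in $Q$.
\end{definition}

For graphs with $Q$ complete, we add a clique over $Q\setminus\tau$ and join it to all old vertices over $\tau$. Directly from the definition,
\begin{equation}\label{eq:join}
(Q,\tau)*\tau\cong Q,\qquad P\subseteq(Q,\tau)*P,\qquad
(Q,\tau)*P'\subseteq(Q,\tau)*P\ \text{ if }P'\subseteq P.
\end{equation}

\begin{definition}[Consistent colorings]
Let $\cP$ be a class of patterns closed under isomorphisms and substructures. An \emph{$m$-consistent family of $r$-colorings} assigns to each $P\in\cP$ with $|P|\le m$ a distribution $\nu_P$ on $r$-colorings of the $t$-subsets of $P$, in such a way that the pullback of $\nu_P$ along any embedding $P'\to P$ is $2^{-m}$-close to $\nu_{P'}$.
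\end{definition}

The next theorem says that the distributions on cells are approximately the marginals of a single distribution, even if no pattern in $\cP$ contains all the cells together.

\begin{theorem}[Dense model theorem]\label{thm:model}
For every $t$, there is a constant $c$ such that the following holds. Let $\cQ$ be a nonempty family of cells closed under substructures. Let $\cP\supseteq\cQ$ be a class of patterns closed under isomorphisms, substructures and the maps $P\mapsto(Q,\tau)*P$ with $\tau\subseteq Q\in\cQ$. Let $r\ge2$, $0<\e<1/2$ and
\[
m\ge(|\cQ|\e^{-1}\log r)^c.
\]
Then, for every $m$-consistent family $(\nu_P)$ of $r$-colorings, there is a random $r$-coloring $u$ of the $t$-vertex cells in $\cQ$ such that, for every $Q\in\cQ$, the distribution of $(u(\tau))_{\tau\subseteq Q,\,|\tau|=t}$ is $\e$-close to $\nu_Q$.
\end{theorem}

This is a finite relative of the Aldous--Hoover theorem (see \cite{Aus}). Infinite versions relative to a structure, under strong amalgamation hypotheses, are due to Ackerman \cite{Ack} and Crane and Towsner \cite{CT}. Braunfeld, Jahel and Marimon \cite{BJM} study exactly consistent random expansions of classes with free amalgamation.

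\subsection{Host lemma}

For graphs $P'\subseteq P$, the \emph{double of $P$ over $P'$} consists of two copies of $P$ glued along $P'$, with no further edges. It is $K_k$-free whenever $P$ is.

\begin{lemma}[Host lemma]\label{lem:host}
Let $k,m\ge2$ and $\ell\ge1$ be integers. There is a $K_k$-free $[k]$-partite graph $\Gamma$ with
\[
\log|\Gamma|\le(5m^k+2\ell)^k
\]
and, for each $K_k$-free $[k]$-partite graph $P$ with $|P|\le2m$, a distribution $\mu_P$ on homomorphisms $P\to\Gamma$, with the following properties. Isomorphisms of patterns preserve these distributions. Moreover, whenever $P'\subseteq P$ and $|P|\le m$:
\begin{enumerate}
\item[(a)] the restriction of $\mu_P$ to $P'$ is $2^{-\ell}$-close to $\mu_{P'}$;
\item[(b)] if $P^+$ is the double of $P$ over $P'$, then $\mu_{P^+}$ is $2^{-\ell}$-close to the distribution obtained by choosing $\phi$ from $\mu_P$ and then choosing $\tilde\phi$ from $\mu_P$ conditioned to agree with $\phi$ on $P'$.
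\end{enumerate}
\end{lemma}

Without the bound, (a) is a consequence of theorems on extending partial automorphisms \cite{Her,HO}. As in the construction of Hodkinson and Otto \cite{HO}, our vertices will carry functions whose compatibility conditions rule out the forbidden cliques.

\subsection{Sampling lemma}

Let $-1\le d<n$. An \emph{assignment} on a set $X$ gives a value in $[r]$ to every subset of $X$ of size at most $d$. An \emph{instance of type $(d,n,r)$} on a finite set $V$ specifies, for every $n$-set $e\subseteq V$, a cost $\psi_e\in[0,1]$ which is a function of an assignment on $e$. For $X\subseteq V$ with $|X|\ge n$, let $\val(X)$ be the minimum, over assignments on $X$, of the average cost of the $n$-subsets of $X$.

\begin{lemma}[Sampling lemma]\label{lem:sampling}
For every $d$, there are $C_d,\alpha_d>0$ such that the following holds for $r\ge2$. For every instance of type $(d,n,r)$ on $V$ and every $s\ge1$ with $n\le s\le|V|$, a uniformly random $s$-set $X\subseteq V$ satisfies
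\[
\val(V)-\EE\val(X)\le C_d\,n^{d+1}\sqrt{\log r}\;s^{-\alpha_d}.
\]
\end{lemma}

For $d=1$, polynomial bounds of this kind are classical \cite{GGR,AFKK}. For larger $d$, the question belongs to nondeterministic property testing \cite{LV,KM}. A closely related polynomial bound, for the distance to a testable graph property, was recently proved by Carenini and Seth \cite{CS}.

\section{The quantitative \NR{} theorem}\label{sec:NR}

In this section, we assume Theorem~\ref{thm:model} and Lemmas~\ref{lem:host} and~\ref{lem:sampling}. Note that $n\le R$ and $r<R^t$ for $R=R_t(n;r)$, the latter because otherwise all $t$-sets could receive different colors.

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorems~\ref{thm:poly} and~\ref{thm:transfer}]
By Theorem~\ref{thm:poly}, there is an ordered structure $C_0\to(B)^A_r$ with $N\le R^{n^{O_{L,t}(1)}}$ vertices. We may assume that every vertex lies in a copy of $B$. Let $J$ be its vertex set, and call a subset of $J$ a face if it is contained in a copy of $B$. Let $\Gamma$ be the graph given by Theorem~\ref{thm:transfer}.

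We define $C$ on the vertex set of $\Gamma$. Order the vertices so that $\pi$ is nondecreasing. Put a tuple in a relation if its vertex set is a clique of $\Gamma$ and its projection lies in that relation in $C_0$. On each clique, $\pi$ is then an isomorphism of ordered structures onto its image. An irreducible substructure of $C$ is a clique of $\Gamma$, so it embeds in $B$ by (i).

Given an $r$-coloring of the copies of $A$ in $C$, give color $1$ to all other $t$-cliques and take $u$ as in (ii). This colors every copy of $A$ in $C_0$ that lies in a copy of $B$, so some copy of $B$ in $C_0$ is monochromatic under $u$. The clique over it given by (ii) is a monochromatic copy of $B$ in $C$. Finally, $\log|C|\le(N^n\log r)^{O_t(n^2)}\le R^{n^{O_{L,t}(1)}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $\cQ$ consist of the complete graphs on the faces, so that $q=|\cQ|\le N^n+1$. Let $\cP$ be the class of $J$-partite graphs in which every clique projects to a face. It is closed under joins, since a clique of $(Q,\tau)*P$ containing a new vertex projects into $Q$. Put $\e=1/(3q)$, let $m=(N^n\log r)^{O_t(1)}$ be large enough for Theorem~\ref{thm:model}, and put $\ell=m+\lceil(n+1)\log N\rceil$.

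Let $\cS$ be the family of minimal non-faces. Each has between $2$ and $n+1$ elements, so $|\cS|\le N^{n+1}$. For $S\in\cS$, let $\Gamma_S$ be the graph from Lemma~\ref{lem:host} with $k=|S|$ and parts indexed by $S$. A vertex of $\Gamma$ over $j$ is a tuple $(j,(x_S)_{S\ni j})$, where $x_S$ is a vertex of $\Gamma_S$ over $j$. Vertices over distinct $j,j'$ are adjacent if their $S$-coordinates are adjacent for every $S\in\cS$ containing both $j$ and $j'$. A clique over $S\in\cS$ would give a $K_{|S|}$ in $\Gamma_S$, so (i) holds. Also
\[
\log|\Gamma|\le\log N+N^{n+1}(5m^{n+1}+2\ell)^{n+1}\le(N^n\log r)^{O_t(n^2)}.
\]

Let $P\in\cP$ with $|P|\le m$. For each $S\in\cS$ independently, map the subgraph of $P$ over $S$ to $\Gamma_S$ using the distribution from Lemma~\ref{lem:host}. Together these maps form a random homomorphism $\phi\colon P\to\Gamma$. Extend $\chi$ by giving color $1$ to all other sets of vertices, and let $\nu_P$ be the distribution of the coloring $T\mapsto\chi(\phi(T))$. Since $|\cS|2^{-\ell}\le2^{-m}$, Lemma~\ref{lem:host}(a) shows that this family is $m$-consistent.

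Take $u$ from Theorem~\ref{thm:model}. For each $Q\in\cQ$, the restriction of $u$ to $Q$ lies outside the support of $\nu_Q$ with probability at most $\e$. As $q\e<1$, some outcome of $u$ has all its restrictions in these supports. This is (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $J=[R]$. For an $n$-set $I\subseteq J$, let $B_I$ be the cell on $I$ which is a copy of $B$ in the natural order. Define $A_T$ similarly for $t$-sets $T$. Let $\cQ$ consist of all substructures of the cells $B_I$, and let $\cP$ be the class of all $J$-partite $L$-structures. Put $\e=1/(3R^n)$ and fix $m\ge n$ large enough for Theorem~\ref{thm:model}.

Let $G$ be a random $J$-partite structure with $N/R$ vertices over each element of $J$, in which each tuple with transversal vertex set is put in each relation of the right arity independently with probability $1/2$. We let $N\to\infty$ with everything else fixed. Suppose that $|P|\le m$ and $v\in P$, and let $b$ be the number of pairs consisting of a relation symbol and such a tuple in $P$ containing $v$. By Chernoff's inequality and a union bound, we may fix $G$ so that, for all such $P$ and $v$, every embedding of $P-v$ in $G$ has $(1+o(1))2^{-b}N/R$ extensions to $P$. Adding vertices one at a time, we see that $B_I$ has $(1+o(1))2^{-a}(N/R)^n$ embeddings and that a uniformly random embedding of $P$ restricts to an $o(1)$-close to uniform embedding of any $P'\subseteq P$. Order $G$ so that $\pi$ is nondecreasing.

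Let $\chi$ be any $r$-coloring of the $t$-subsets of $G$. Pulling it back along uniformly random embeddings gives an $m$-consistent family $(\nu_P)$, provided that $N$ is large. Take $u$ from Theorem~\ref{thm:model}. Color each $t$-set $T\subseteq[R]$ with $u(A_T)$ if $A_T\in\cQ$ and with $1$ otherwise. By the definition of $R$, in every outcome there is an $I$ for which $u$ is constant on the copies of $A$ in $B_I$. Hence
\[
\sum_I\nu_{B_I}(\text{all copies of $A$ have the same color})\ge1-R^n\e=2/3.
\]
It follows that $\chi$ has at least $(2/3-o(1))2^{-a}(N/R)^n\ge2^{-a}R^{-n}\binom Nn$ monochromatic copies of $B$.

Now form the instance of type $(t,n,r)$ on the vertex set $V$ of $G$ in which an $n$-set costs $1$ if it is a copy of $B$ whose copies of $A$ all have the same value, and costs $0$ otherwise. We have shown that $\val(V)\ge2^{-a}R^{-n}$. By Lemma~\ref{lem:sampling}, there is an $s$-set $X$ with $\val(X)>0$ as soon as
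\[
s^{\alpha_t}>C_t\,n^{t+1}\sqrt{\log r}\;2^aR^n.
\]
This holds for some $s$ with $n\le s\le(2^aR^n)^{O_t(1)}$. The substructure $C$ induced on $X$ satisfies $C\to(B)^A_r$.

For the last assertion, delete from the relations of $C$ all tuples that are not contained in a copy of $B$. Every copy of $B$ survives unchanged, so the Ramsey property is preserved.
\end{proof}

\section{Folkman numbers}\label{sec:folkman}

R\"odl, Ruci\'nski and Schacht \cite[Theorem~1]{RRS} proved that
\[
f_2(n;r)\le2^{O(n^4\log n+n^3r\log r)}
\]
for $n\ge3$ and $r\ge2$. Theorem~\ref{thm:folkman} follows from this bound and $t-2$ applications of the next proposition.

\begin{proposition}\label{prop:step}
There is an absolute constant $c$ such that, for $3\le t<n$ and $r\ge2$,
\[
\log f_t(n;r)\le f_{t-1}(n-1;r)^{cn^2}.
\]
\end{proposition}

Following Erd\H{o}s and Rado \cite{ER}, we look for a subgraph in which the color of a $t$-clique does not depend on its last vertex. Basu, R\"odl and Sales \cite[\S3]{BRS} used this argument in a dense random graph. In the clique-free setting, we need to know that the colors seen by a new vertex are almost unaffected by its other adjacencies. This is the content of the claim below, an infinite analogue of which follows from the work of Jahel and Tsankov \cite{JT}.

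\begin{proof}
Let $M=f_{t-1}(n-1;r)$, and let $G$ be a $K_n$-free graph on $[M]$ with $G\to(K_{n-1})^{K_{t-1}}_r$. Note that $M\ge n$ and $r<M^{t-1}$. Form $P$ by adding to $G$ a last vertex $z$ adjacent to all the others. With $k=n+1$, the graph $P$ is $K_k$-free. Put
\[
W=r^{M^{t-1}},\qquad\beta_j=(2W)^{-j},\qquad\beta=\beta_M,
\]
and let $\ell$ be the least integer for which $\eta=2^{-\ell}$ satisfies
\begin{equation}\label{eq:eta}
192\,W\eta/\beta^2\le(\beta/4)^M.
\end{equation}
Then $\ell=O(M^2\log W)=M^{O(n)}$.

Take $\Gamma$ from Lemma~\ref{lem:host} with $m=k(M+2)$. Let $\Gamma^*$ be the graph whose vertices are the tuples $(x_1,\dots,x_k)$ with $x_i\in\Gamma$ over $i$, where $x$ and $x'$ are adjacent if $x_ix'_j$ is an edge of $\Gamma$ for all $i\ne j$. Given $k$ pairwise adjacent vertices, not necessarily distinct, we would obtain a $K_k$ in $\Gamma$ by taking the $i$th coordinate of the $i$th vertex. So $\Gamma^*$ has no loops and no $K_k$. Moreover, $\log|\Gamma^*|\le k\log|\Gamma|\le M^{O(n^2)}$. We will show that $\Gamma^*\to(K_n)^{K_t}_r$.

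A homomorphism $F\to\Gamma^*$ is the same as a homomorphism from the $[k]$-partite graph $F\times K_k$ to $\Gamma$, where $\times$ is the tensor product. The map $F\mapsto F\times K_k$ preserves $K_k$-freeness, induced subgraphs and doubles. We therefore obtain distributions $\mu_F$ on homomorphisms $F\to\Gamma^*$ which satisfy (a) and (b) of Lemma~\ref{lem:host} for $K_k$-free graphs $F$ with at most $M+2$ vertices. From now on, $\phi$ has distribution $\mu_P$ and $\phi_X$ denotes its restriction to $X$.

\begin{claim}
Let $v\in P$, let $X\subseteq X'$ be sets of vertices of $P-v$, and put $F=P[X\cup\{v\}]$. Let $f$ be a $[0,1]$-valued function of a homomorphism $F\to\Gamma^*$. Let $g$ be the conditional expectation of $f$ under $\mu_F$ given the restriction to $X$, with $g=0$ where this is undefined. Then
\[
\EE\bigl[(\EE[f\mid\phi_{X'}]-g)^2\bigr]\le6\eta.
\]
\end{claim}

\noindent\emph{Proof of Claim.}
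Conditional expectation is a contraction in $L^2$, so we may assume that $X'$ consists of all vertices other than $v$. Let $\sigma$ be the mean of $g^2$ under $\mu_F$, which is also the mean of $fg$. By (a), both $\EE g^2$ and $\EE fg$ are within $\eta$ of $\sigma$. Next, $\EE[\EE[f\mid\phi_{X'}]^2]$ is the mean of $f\tilde f$, where $\tilde f$ is evaluated at a conditionally independent second image of $v$. We change the underlying distribution three times: by (b), to that of the double of $P$ over $X'$; by (a), to that of the double of $F$ over $X$; and by (b), to two samples from $\mu_F$ which are conditionally independent over $X$. Each change costs at most $\eta$, and the final mean is $\sigma$. Expanding the square proves the claim.\hfill$\square$

\medskip

Fix an $r$-coloring $\chi$ of the $t$-cliques of $\Gamma^*$. We let $\kappa$ range over the $r$-colorings of the $(t-1)$-cliques of $G$, of which there are at most $W$. For $X\subseteq[M]$ and $v\in P$ adjacent to all of $X$, let $E(X,v,\kappa)$ be the event that
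\[
\chi(\phi(T\cup\{v\}))=\kappa(T)\quad\text{for every $(t-1)$-clique }T\subseteq X.
\]
When the claim is applied to the indicator of this event, the function $g$ does not depend on $v$, because $F$ is always the cone over $G[X]$.

For $0\le j<M$, let $N_j$ be the set of neighbors of $j+1$ in $[j]$. By the claim, each of the differences
\begin{align}
&\PP(E(N_j,j+1,\kappa)\mid\phi_{[j]})-\PP(E(N_j,z,\kappa)\mid\phi_{[j]}),\label{eq:d1}\\
&\PP(E([j],z,\kappa)\mid\phi_{[j+1]})-\PP(E([j],z,\kappa)\mid\phi_{[j]})\label{eq:d2}
\end{align}
has mean square at most $24\eta$. Hence, for fixed $j$, the probability that \eqref{eq:d1} exceeds $\beta/2$ in absolute value for some $\kappa$ is at most $96W\eta/\beta^2$. The same holds for \eqref{eq:d2}.

Let $\cG_j$ be the event, determined by $\phi_{[j]}$, that some $\kappa$ satisfies
\[
E(N_i,i+1,\kappa)\text{ holds for all }0\le i<j
\quad\text{and}\quad
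\PP(E([j],z,\kappa)\mid\phi_{[j]})\ge\beta_j.
\]
The event $\cG_0$ is certain. Suppose that $\cG_j$ holds with witness $\kappa$ and that \eqref{eq:d1} is at least $-\beta/2$. Since $E([j],z,\kappa)$ implies $E(N_j,z,\kappa)$, the event $E(N_j,j+1,\kappa)$ has conditional probability at least $\beta/2$. If it occurs and \eqref{eq:d2} is at least $-\beta/2$, then $\PP(E([j],z,\kappa)\mid\phi_{[j+1]})\ge\beta_j/2$. By the pigeonhole principle, some $\kappa'$ which agrees with $\kappa$ inside $[j]$ then witnesses $\cG_{j+1}$. Using \eqref{eq:eta}, we conclude that
\[
\PP(\cG_{j+1})\ge(\beta/2)\,\PP(\cG_j)-(\beta/4)^M.
\]
By induction, $\PP(\cG_j)\ge(\beta/4)^j$ for all $j\le M$.

In particular, there are $\phi$ and $\kappa$ for which $E([M],z,\kappa)$ and all the events $E(N_i,i+1,\kappa)$ hold. The image of each $t$-clique of $P$ then has the color that $\kappa$ gives to its first $t-1$ vertices. Choose a copy of $K_{n-1}$ in $G$ which is monochromatic under $\kappa$ and add $z$. Its image is a monochromatic $K_n$ in $\Gamma^*$.
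\end{proof}

\section{The dense model theorem}\label{sec:model}

In this section, we prove Theorem~\ref{thm:model}. We condition on the colors seen by auxiliary vertices, as in the proofs of the Aldous--Hoover theorem \cite{Aus} and in Ishigami's regularization by sampling \cite{Ish}. We measure progress by entropy, as in Tao's proof of the regularity lemma \cite{Tao}. The join supplies auxiliary vertices which imitate the rest of a cell without taking us out of $\cP$.

Put $q=|\cQ|$, $\eta=2^{-m}$ and $\delta=(\e/4tq)^2$. Every cell in $\cQ$ has at most $q$ vertices and at most $q$ substructures. If $\chi$ colors a pattern containing $P'$, we write $\chi[P']$ for its restriction to $P'$.

Consider two $\eta$-close distributions on the colorings of a pattern with at most $m$ vertices. By Fano's inequality, applied to an optimal coupling, the conditional entropies of one function of the coloring given another differ under the two distributions by at most
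\[
\gamma=2\bigl(\eta m^t\log r+H_2(\eta)\bigr),
\]
where $H_2$ is the binary entropy function. Since $\eta$ is exponentially small in $m$, taking $c$ large ensures that
\begin{equation}\label{eq:small}
\gamma\le\delta/2q\qquad\text{and}\qquad\eta\le\e/8tq.
\end{equation}

\subsection{Entropy decrement}

A \emph{scaffold} is a finite sequence $K=((Q_1,\tau_1),\dots,(Q_p,\tau_p))$ with $\tau_i\subseteq Q_i\in\cQ$. Put
\[
K*P=(Q_1,\tau_1)*\bigl(\cdots*((Q_p,\tau_p)*P)\bigr),
\]
and let $\|K\|$ be the number of vertices added to $P$. A scaffold $K'$ \emph{extends} $K$ if $K$ is an initial segment of it. We write $K+(Q,\tau)$ for the result of appending $(Q,\tau)$ to $K$. By \eqref{eq:join}, we have $K*P'\subseteq K'*P$ whenever $K'$ extends $K$ and $P'\subseteq P$. We also have the key identity
\begin{equation}\label{eq:key}
(K+(Q,\tau))*\tau\cong K*Q.
\end{equation}

\begin{lemma}\label{lem:decrement}
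Let $1\le d\le t$, and let $K$ be a scaffold with $\|K\|+q\le M$. Suppose that $M'=M+3q^2\delta^{-1}M^t\log r$ is at most $m$. Then $K$ has an extension $K'$ with $\|K'\|+q\le M'$ and the following property. For $\tau\subseteq Q\in\cQ$ with $|\tau|=d$, put $Y_\tau=\chi[K*\tau]$, and let $Z_{Q,\tau}$ list the colors of the $t$-subsets of $K'*Q$ that do not contain $\tau$. Then, under $\nu_{K'*Q}$,
\[
I(Y_\tau;Z_{Q,\tau}\mid Z_{\tau,\tau})\le2\delta.
\]
\end{lemma}

\begin{proof}
For an extension $K'$ of $K$ and a $d$-vertex cell $\tau\in\cQ$, let $h(K',\tau)=H(Y_\tau\mid Z_{\tau,\tau})$, where $Z_{\tau,\tau}$ is defined using $K'$ and the entropy is computed under $\nu_{K'*\tau}$. Then $0\le h(K',\tau)\le M^t\log r$. Extending $K'$ enlarges the list on which we condition, so by consistency it increases $h(K',\tau)$ by at most $\gamma$.

Start with $K'=K$. While there are $\tau\subseteq Q\in\cQ$ with $|\tau|=d$ and
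\[
h(K'+(Q,\tau),\tau)<h(K',\tau)-\delta,
\]
append $(Q,\tau)$ to $K'$. Each step lowers $\sum_\tau h(K',\tau)$ by at least $\delta-q\gamma\ge\delta/2$. So the process stops after at most $2q\delta^{-1}M^t\log r$ steps. Each step adds at most $q$ vertices, so $\|K'\|+q\le M'$ and all the patterns that arise have at most $m$ vertices.

For the final $K'$, work under $\nu_{K'*Q}$. By consistency, $H(Y_\tau\mid Z_{\tau,\tau})\le h(K',\tau)+\gamma$. By \eqref{eq:key} and consistency,
\[
H(Y_\tau\mid Z_{Q,\tau})\ge h(K'+(Q,\tau),\tau)-\gamma\ge h(K',\tau)-\delta-\gamma.
\]
Since $Z_{Q,\tau}$ determines $Z_{\tau,\tau}$, the mutual information is the difference of these two entropies, which is at most $\delta+2\gamma\le2\delta$.
\end{proof}

\subsection{Construction of the model}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let $K_t$ be the empty scaffold. For $d=t,t-1,\dots,1$, let $K_{d-1}$ be the extension of $K_d$ given by Lemma~\ref{lem:decrement} for this value of $d$. We start with $M=q$ and apply the map $M\mapsto M'$ exactly $t$ times. The result is $(q\e^{-1}\log r)^{O_t(1)}$, so the lemma applies at every stage if $c$ is large.

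For $\tau\in\cQ$ with $|\tau|=d\le t$, put $Y_\tau=\chi[K_d*\tau]$. When $d=t$, this is just the color of $\tau$. For $d\ge1$, let $\partial\tau$ be the set of substructures of $\tau$ with $d-1$ vertices. The list $Z_{\tau,\tau}$ from the $d$th application of the lemma carries the same information as $(Y_\sigma)_{\sigma\in\partial\tau}$. Let $\kappa_\tau$ be the conditional distribution of $Y_\tau$ given $(Y_\sigma)_{\sigma\in\partial\tau}$ under $\nu_{K_{d-1}*\tau}$, defined arbitrarily when the condition has probability zero.

We define random colorings $y_\tau$ of $K_{|\tau|}*\tau$ for all $\tau\in\cQ$ with at most $t$ vertices. Choose $y_\emptyset$ from $\nu_{K_0*\emptyset}$. For $d=1,\dots,t$, choose each $y_\tau$ with $|\tau|=d$ from $\kappa_\tau(\,\cdot\mid(y_\sigma)_{\sigma\in\partial\tau})$, independently given the earlier levels. Finally, put $u(\tau)=y_\tau$ when $|\tau|=t$.

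Fix $Q\in\cQ$ with $|Q|\ge t$. Let $\mathbf Y_d$ and $\mathbf y_d$ be the lists of the $Y_\tau$ and the $y_\tau$ over $\tau\subseteq Q$ with $|\tau|=d$. Let $e_d$ be the total variation distance between the distribution of $\mathbf y_d$ and that of $\mathbf Y_d$ under $\nu_{K_d*Q}$. We have $e_0\le\eta$, and we must show that $e_t\le\e$.

Let $d\ge1$ and work under $\nu_{K_{d-1}*Q}$. By Lemma~\ref{lem:decrement} and Pinsker's inequality, the conditional distributions of $Y_\tau$ given $Z_{Q,\tau}$ and given $Z_{\tau,\tau}$ are at average distance at most $\sqrt\delta$. The latter is at average distance at most $2\eta$ from $\kappa_\tau$, because the joint distributions defining them are $\eta$-close. By convexity, the conditional distribution of $Y_\tau$ given any function of $Z_{Q,\tau}$ which determines $Z_{\tau,\tau}$ is at average distance at most $\sqrt\delta+2\eta$ from $\kappa_\tau$.

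One such function is $\mathbf Y_{d-1}$ together with any collection of the other entries of $\mathbf Y_d$, since none of the patterns involved contains $\tau$. We may therefore reveal the at most $q$ entries of $\mathbf Y_d$ one at a time and couple each with a sample from the corresponding $\kappa_\tau$. This shows that $\mathbf Y_d$ is $q(\sqrt\delta+2\eta)$-close in distribution to the result of applying these kernels independently to $\mathbf Y_{d-1}$. Applying a kernel does not increase total variation distance, and passing from $\nu_{K_{d-1}*Q}$ to $\nu_{K_d*Q}$ costs at most $\eta$. Hence
\[
e_d\le e_{d-1}+q(\sqrt\delta+2\eta)+\eta.
\]
By \eqref{eq:small}, we obtain $e_t\le tq\sqrt\delta+4tq\eta\le\e$.
\end{proof}

\section{The host lemma}\label{sec:host}

We now prove Lemma~\ref{lem:host}. Cliques are excluded by a parity obstruction of the kind introduced by Tseitin \cite{Tse}. We express it through multilinear forms in order to keep the graph small.

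\subsection{The construction}

Let $D=5m^k+2\ell$ and $U=\FF_2^D$. A \emph{label} is a vector in $U$ with first coordinate $1$. Let $z_1,\dots,z_k$ be variables ranging over $U$. Let $b_1$ be the product of the first coordinates of $z_2,\dots,z_k$, and let $b_i=0$ for $i\ne1$.

A vertex of $\Gamma$ over $i$ consists of a label $\lambda$ and, for each $j\ne i$, a multilinear form $f_j$ in the variables $(z_p)_{p\ne i}$, subject to
\begin{equation}\label{eq:vertex}
\sum_{j\ne i}f_j=b_i.
\end{equation}
A vertex $(\lambda,f)$ over $i$ is adjacent to a vertex $(\lambda',f')$ over $j\ne i$ if
\begin{equation}\label{eq:edge}
f_j|_{z_j=\lambda'}=f'_i|_{z_i=\lambda}
\end{equation}
as forms in the remaining $k-2$ variables. We have $\log|\Gamma|\le\log k+D+(k-2)D^{k-1}\le D^k$.

Suppose that $\Gamma$ contains a $K_k$. Substitute its $k$ labels for the variables and add up the $k$ equations \eqref{eq:vertex}. The terms on the left cancel in pairs by \eqref{eq:edge}, while the right-hand sides sum to $1$. This contradiction shows that $\Gamma$ is $K_k$-free.

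\subsection{Counting homomorphisms}

Call a labeling of a graph \emph{generic} if its labels are linearly independent, and call a homomorphism to $\Gamma$ generic if its labeling is. Put
\[
w(P)=2^{(k-2)D^{k-1}|P|-D^{k-2}e(P)},
\]
where $e(P)$ is the number of edges of $P$.

\begin{lemma}\label{lem:count}
Let $P$ be a $K_k$-free $[k]$-partite graph with a generic labeling $(\lambda_v)$.
\begin{enumerate}
\item[(i)] Exactly $w(P)$ homomorphisms $P\to\Gamma$ have this labeling.
\item[(ii)] If $P'\subseteq P$, then at most $2^{|P|^k}w(P)/w(P')$ of them have any given restriction to $P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
With the labels fixed, \eqref{eq:vertex} and \eqref{eq:edge} form a linear system in the forms $f_{v,j}$ attached to the vertices $v$ of $P$. It has $(k-1)D^{k-1}$ unknowns and $D^{k-1}$ equations for each vertex, and $D^{k-2}$ equations for each edge. For (i), it suffices to show that the linear parts of these equations are linearly independent.

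Linear functionals on multilinear forms are tensors. A dependency therefore consists of tensors $T_v\in\bigotimes_{p\ne\pi(v)}U$ for the vertices and $\xi_{vv'}\in\bigotimes_{p\ne\pi(v),\pi(v')}U$ for the edges. Collecting the terms involving $f_{v,j}$ shows that they satisfy
\begin{equation}\label{eq:dep}
T_v=\sum_{v'\in N_j(v)}\lambda_{v'}\otimes\xi_{vv'}\qquad\text{for all $v$ and all $j\ne\pi(v)$},
\end{equation}
where $N_j(v)$ is the set of neighbors of $v$ over $j$ and $\lambda_{v'}$ occupies position $j$. Extend the labels to a basis of $U$ and expand all tensors in this basis. Then \eqref{eq:dep} says the following. The coefficient of $T_v$ at a tuple of basis vectors is zero unless the $j$th entry is $\lambda_{v'}$ for some $v'\in N_j(v)$. In that case, it equals the coefficient of $\xi_{vv'}$ at the remaining entries.

Suppose that $T_v\ne0$, where $v$ lies over $i$. Then $T_v$ has a nonzero coefficient at a tuple $(\lambda_{v_p})_{p\ne i}$ with $v_p\in N_p(v)$ for each $p$. Put $v_i=v$ and let $j\ne i$. The coefficient of $\xi_{v_iv_j}$ at $(\lambda_{v_p})_{p\ne i,j}$ is nonzero. By \eqref{eq:dep} for $v_j$ in direction $i$, so is the coefficient of $T_{v_j}$ at $(\lambda_{v_p})_{p\ne j}$. It follows that $v_j$ is adjacent to every other $v_p$. Thus $v_1,\dots,v_k$ form a clique, a contradiction. So every $T_v$ vanishes, and then every $\xi_{vv'}$ vanishes by \eqref{eq:dep}.

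For (ii), keep only the unknowns and vertex equations outside $P'$ and the equations of the edges not contained in $P'$. A dependency now satisfies \eqref{eq:dep} for all $v\notin P'$. It is determined by the tensors $T_v$, each of which is supported on tuples of labels. So the space of dependencies has dimension at most $|P|^k$, and the bound follows.
\end{proof}

Part (i) is a linear forms condition for $K_k$-free patterns. As is usual with such conditions (see, for example, \cite[\S6]{CFZ}), the counts for a pattern and its double show that the number of extensions is nearly constant. Part (ii) controls the labelings that are not generic.

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Let $\mu_P$ be the uniform distribution on generic homomorphisms $P\to\Gamma$. Fix $P'\subseteq P$ with $|P|\le m$, and put
\[
G=2^{m^k},\qquad\theta=2^{3m-D},\qquad\zeta=\sqrt{3\theta}\,G.
\]
By the choice of $D$, we have $2\zeta\le2^{-\ell}$. If a generic labeling is extended by uniformly random labels to at most $2m$ vertices, the result fails to be generic with probability at most $2m\cdot2^{2m-D}\le\theta$.

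Let $x$ have distribution $\mu_{P'}$, and let $\lambda,\tilde\lambda$ be independent uniformly random labelings of $P\setminus P'$. Let $g(x,\lambda)$ be the number of generic extensions of $x$ to $P$ with new labels $\lambda$, divided by $w(P)/w(P')$. Put $h(x)=\EE_\lambda g(x,\lambda)$. By Lemma~\ref{lem:count}(ii), $0\le g\le G$.

Condition on all the labels. By Lemma~\ref{lem:count}(i), the mean of $g(x,\lambda)$ is $1$ if the labeling of $P$ is generic. Since $w(P^+)=w(P)^2/w(P')$, the mean of $g(x,\lambda)g(x,\tilde\lambda)$ is $1$ if the labeling of $P^+$ is generic. Hence
\[
1-\theta\le\EE h\le1,\qquad\EE h^2\le1+\theta G^2,\qquad\EE(h-1)^2\le\zeta^2.
\]
The restriction of $\mu_P$ to $P'$ has density $h/\EE h$ with respect to $\mu_{P'}$, and $\EE|h/\EE h-1|\le\theta+\zeta$. This proves (a).

For (b), consider the pairs of generic homomorphisms $P\to\Gamma$ which agree on $P'$. Let $\omega$ be the multiple of counting measure on these pairs that gives total weight $\mu_{P'}(x)h(x)^2$ to the pairs extending $x$. The distribution described in (b) is also uniform on the pairs extending $x$, and gives them total weight $\mu_{P'}(x)h(x)/\EE h$. Its $\ell^1$ distance from $\omega$ is therefore
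\[
\EE|h^2-h/\EE h|\le\|h\|_2\|h-1\|_2+\theta\le3\zeta.
\]
On the other hand, the pairs whose joint labeling is not generic have $\omega$-measure at most $\theta G^2$, and the rest of $\omega$ is $\mu_{P^+}$ multiplied by a number in $[1-\theta,1]$. So the $\ell^1$ distance between $\omega$ and $\mu_{P^+}$ is at most $\zeta$. The total variation distance in (b) is thus at most $2\zeta\le2^{-\ell}$.
\end{proof}

\section{The sampling lemma}\label{sec:sampling}

We enlarge the sample one vertex at a time and show that a new vertex can do almost as well as an old one. To compare them, we estimate the best response of each vertex on a much smaller set, which has few enough assignments for a union bound. A similar device is used for graphs in \cite[\S4]{Ind}.

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
We use induction on $d$. When $d=-1$, there are no variables and the left-hand side is zero, so we may put $\alpha_{-1}=1/2$. For $d\ge0$, put $\rho=1/(2d+2)$ and $\alpha_d=\rho\alpha_{d-1}\le1/4$. We may assume that $s^\rho\ge2n$, since otherwise the bound is trivial for $C_d\ge2$. Let $N=|V|$ and let $v(s)$ be the mean of $\val(X)$ over $s$-sets $X$. We will bound $v(s+1)-v(s)$ for $s<N$.

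Given $Y\subseteq V$, an assignment $w$ on $Y$ and a vertex $x\notin Y$, define the \emph{link instance} on $Y$ as follows. The value assigned to a set $S$ with $|S|\le d-1$ is interpreted as the value of $S\cup\{x\}$. The cost of an $(n-1)$-set $e$ is $\psi_{e\cup\{x\}}$, where sets not containing $x$ take their values from $w$. This instance has type $(d-1,n-1,r)$. Let $b(x,Y,w)$ be its value.

Let $y=\lfloor s^\rho\rfloor$, so that $n\le y\le s/2$. Let $X$ be a random $s$-set and $u$ an optimal assignment on it. Choose $x\in V\setminus X$, a $y$-set $Y\subseteq X$ and $z\in X\setminus Y$ uniformly at random. A fraction $n/(s+1)$ of the $n$-subsets of $X\cup\{x\}$ contain $x$. Extending $u$ optimally therefore gives
\begin{equation}\label{eq:s1}
v(s+1)-v(s)\le\frac n{s+1}\bigl(\EE\,b(x,X,u)-v(s)\bigr).
\end{equation}
The induction hypothesis, applied to the link instance of $x$ on $X$, gives
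\begin{equation}\label{eq:s2}
\EE\,b(x,X,u)\le\EE\,b(x,Y,u|_Y)+C_{d-1}n^d\sqrt{\log r}\;y^{-\alpha_{d-1}}.
\end{equation}
The values of $u$ on sets containing $z$ form one possible assignment for the link instance of $z$, so
\begin{equation}\label{eq:s3}
\EE\,b(z,Y,u|_Y)\le v(s).
\end{equation}

It remains to compare $x$ with $z$. Given $Y$, the sets $X\setminus Y$ and $V\setminus X$ are uniformly random subsets of $V\setminus Y$ of sizes $s-y\ge s/2$ and $N-s$. By Hoeffding's theorem \cite{Hoe}, the deviation $\Delta$ of the mean of a sample of $p$ numbers in $[0,1]$, drawn without replacement, from the population mean satisfies $\EE e^{\lambda\Delta}\le e^{\lambda^2/8p}$ for all real $\lambda$. So the expected maximum of $W$ such deviations, or of their negatives, is at most $\sqrt{(\ln W)/2p}$. We apply this to the functions $b(\,\cdot\,,Y,w)$ on $V\setminus Y$, where $w$ runs over all assignments on $Y$. Their number satisfies $\ln W\le(y+1)^d\log r\le2^ds^{1/2}\log r$. Hence
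\begin{equation}\label{eq:s4}
\EE\,b(x,Y,u|_Y)-\EE\,b(z,Y,u|_Y)\le2^{d/2}s^{1/4}\sqrt{\log r}\,\bigl(s^{-1/2}+(N-s)^{-1/2}\bigr).
\end{equation}

Combining \eqref{eq:s1}--\eqref{eq:s4}, we obtain
\[
v(s+1)-v(s)\le O_d(1)\,n^{d+1}\sqrt{\log r}\,\bigl(s^{-1-\alpha_d}+s^{-3/4}(N-s)^{-1/2}\bigr).
\]
We sum this over all sample sizes from $s$ to $N-1$. Since $\sum_{j=1}^{N-1}j^{-3/4}(N-j)^{-1/2}=O(N^{-1/4})$ and $v(N)=\val(V)$, the lemma follows.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\noindent\textbf{The remaining exponential.}
For at least four colors, our results show that the optimal tower height in Theorem~\ref{thm:NR} is either $|A|$ or $|A|+1$. They do not decide between the two in general. The loss comes from Lemma~\ref{lem:host}, which we apply to patterns whose size is a power of $R$. The proof of Theorem~\ref{thm:folkman} avoids it by using a vertex adjacent to the whole of a smaller Ramsey graph, and for general $B$ such a vertex creates a forbidden substructure. A version of Theorem~\ref{thm:transfer} with $|\Gamma|\le(N\log r)^{n^{O_t(1)}}$ would close the gap.

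\medskip

\noindent\textbf{Random graphs.}
The bound in \cite{RRS} comes from a sparse random graph. It would be interesting to know whether such graphs also work for colorings of larger cliques. For example, a typical triangle of $G(N,p)$ lies in many copies of $K_4$ once $p\ge N^{-1/3+\e}$. Is it then true with high probability that $G(N,p)\to(K_4)^{K_3}_2$?

\end{document}
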